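# Inverse Hamiltonian reduction in type A at every level, and its descent to simple W-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adamović, Kawasetsu and Ridout embedded the Bershadsky–Polyakov algebra in $W_3\otimes\Pi$ and found the levels at which the embedding descends to simple quotients. We extend both results to every comparable pair of nilpotent orbits of $\mathfrak{sl}_N$. The embeddings exist at every level. At noncritical level they descend exactly when an explicit arithmetic condition holds. The same condition determines the nilpotent part of the associated variety of every noncritical simple W-algebra of $\mathfrak{sl}_N$.

## 1. Introduction

Let $\mathfrak g=\mathfrak{sl}_N$. For a partition $\mu$ of $N$, let $\mathbb O_\mu\ni f_\mu$ be the nilpotent orbit, $S_\mu$ the Slodowy slice, and $W^k_\mu=W^k(\mathfrak g,f_\mu)$ the universal W-algebra. For $k\ne-N$ it has a unique maximal ideal $M_\mu$, and we put $W_{k,\mu}=W^k_\mu/M_\mu$. Set
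$$s_i(\mu)=\dim\ker f_\mu^{\,i}=\sum_X\min(\mu_X,i).$$
The closure order $\mu\le\lambda$ means that $s_i(\mu)\ge s_i(\lambda)$ for all $i$. Let $B$ be the $\beta\gamma$ system and $\Pi$ the half-lattice vertex algebra.

### Known results

After the $\mathfrak{sl}_2$ case [S, Ad], Adamović, Kawasetsu and Ridout [AKR] constructed $W^k_{(2,1)}\hookrightarrow W^k_{(3)}\otimes\Pi$ for all $k$. For $k\ne-3$ they showed that it descends to simple quotients if and only if $2k+3\notin\mathbb Z_{\ge0}$. The best later results in type A known to me are the following.

* **Universal algebras.** Embeddings are known for hook partitions [F1, F2], for $\mathfrak{sl}_4$ [FFFN], and for Virasoro-type reductions of height two [FKN]. Butson and Nair [BN] treat all partitions, but only at *generic level* and for $\hbar$-adic vertex algebras.
* **Simple quotients.** The pair $(1^3)<(2,1)$ is treated in [ACG]. For $(N-1,1)<(N)$, Fehily [F1] proved descent if and only if $i(k+N-1)\notin\mathbb Z_{\ge1}$ for $1\le i\le N-1$. I know of no criterion for general pairs.
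* **Associated varieties.** Arakawa [Ar] determined the associated variety of $L_k(\mathfrak g)$ at admissible levels. Shan, Yan and Zhao [SYZ] conjecture its form at rational levels and survey the known cases.

### New results

A *move* $\mu\to\nu$ replaces two parts $\mu_P,\mu_Q$, with $P<Q$, by $\mu_P+1,\mu_Q-1$, where the resulting sequence $\nu$ is required to be weakly decreasing. Write
$$p=\mu_P,\qquad q=\mu_Q,\qquad r=Q-P,\qquad \mathcal F_r=\Pi\otimes B^{\otimes(r-1)}.$$
Since $\dim S_\mu=\sum_X(2X-1)\mu_X-1$, we have $\dim S_\mu-\dim S_\nu=2r$. Any $\mu\le\lambda$ are joined by a chain of moves, each satisfying $r=1$ or $p=q$ [Br].

**Theorem A.** For every $k\in\mathbb C$ and every move $\mu\to\nu$ there is an embedding of vertex algebras
$$\Phi:W^k_\mu\hookrightarrow W^k_\nu\otimes\mathcal F_r .$$
It sends a generator $G$ to $e^c\in\Pi$ and identifies the target with the localisation $W^k_\mu[G_{(-1)}^{-1}]$.

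Composing along a chain of $t$ moves from $\mu$ to $\lambda$ gives
$$W^k_\mu\hookrightarrow W^k_\lambda\otimes\Pi^{\otimes t}\otimes B^{\otimes(n-t)},\qquad 2n=\dim\mathbb O_\lambda-\dim\mathbb O_\mu. \tag{1}$$

**Theorem B.** Let $k\ne-N$ and $\mu\le\lambda$, and fix any chain of moves from $\mu$ to $\lambda$. The following are equivalent.

1. The map (1) induces an embedding $W_{k,\mu}\hookrightarrow W_{k,\lambda}\otimes\Pi^{\otimes t}\otimes B^{\otimes(n-t)}$.
2. The associated variety $X(W_{k,\mu})\subset S_\mu$ contains $\mathbb O_\lambda\cap S_\mu$.
3. For every $i\ge1$ with $s_i(\lambda)\ne s_i(\mu)$,
$$i(k+N)-s_i(\lambda)\notin\mathbb Z_{\ge1}.$$

We call the third condition $\star(\mu,\lambda)$. For $(N-1,1)<(N)$ it is Fehily's condition, which for $N=3$ is that of [AKR]. For $(1^N)<(2,1^{N-2})$ it reads $k\notin\mathbb Z_{\ge0}$. For $(2,2)<(3,1)$ it reads $2k+4\notin\mathbb Z_{\ge0}$.

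Rewriting the equivalence of conditions 2 and 3 in terms of ranks gives the following.

**Corollary C.** Let $k+N=a/b$ with $a,b$ coprime positive integers. A nilpotent $z\in S_\mu$ lies in $X(W_{k,\mu})$ if and only if
$$\operatorname{rk}z^{jb}\le\max\{\operatorname{rk}f_\mu^{\,jb},\ N-ja\}\quad\text{for all }j\ge1.$$

We do not assume that $k$ is admissible, or that the Drinfeld–Sokolov reduction of $L_k(\mathfrak g)$ is nonzero. The special case $\mu=(1^N)$ of the corollary concerns $L_k(\mathfrak g)$, which is also studied in the recent preprints [P1, P2]; I claim no priority for that case.

Theorem A is proved by explicit automorphisms of BRST complexes, so the level plays no role. Theorem B reduces to deciding when $G$ is nilpotent in $W_{k,\mu}$, which we do in a shifted Yangian.

Several ideas are borrowed. Viewing inverse reduction as a localisation follows [BN]. Lemma 3 is a chiral form of root exchange [GGS], related to the change of Lagrangian in [GG] and to reduction by stages [GJ]. Untwisting a BRST differential by an automorphism is also used in [ACF].

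## 2. BRST complexes and their automorphisms

Elements $v,w$ of a vertex superalgebra *commute* if $v_{(n)}w=0$ for all $n\ge0$. Products of fields are normally ordered.

### Free fields

The algebra $B$ is generated by $\beta,\gamma$ with $\beta_{(0)}\gamma=1$. We write
$$\Pi=\bigoplus_{m\in\mathbb Z}\mathbb C[c_{(-n)},c^*_{(-n)}:n\ge1]\,e^{mc},\qquad \langle c,c\rangle=\langle c^*,c^*\rangle=0,\quad\langle c,c^*\rangle=1.$$
Bosonisation [FMS] embeds $B$ in $\Pi$ by $\gamma=e^c$ and $\beta=(c^*+\frac12c)_{(-1)}e^{-c}$.

Filter $\Pi$ by the number of $c^*$-modes. Then $\operatorname{gr}\Pi=\mathbb C[\gamma^{\pm1},\partial\gamma,\dots,\beta,\partial\beta,\dots]$, and $\gamma_{(-1)}$ acts on it as multiplication by $\gamma$. Hence $\gamma_{(-1)}$ is bijective on $\Pi$, and as $\mathbb C[\gamma_{(-1)}]$-modules
$$\Pi=B[\gamma_{(-1)}^{-1}]. \tag{2}$$

For a vector space $\mathfrak l$, let $\Lambda(\mathfrak l)$ be generated by odd fields $\psi_u,\psi^\xi$, for $u\in\mathfrak l$ and $\xi\in\mathfrak l^*$, with $(\psi_u)_{(0)}\psi^\xi=\xi(u)$. Given a basis $u_i$, write $\psi^i$ for the ghosts of the dual basis.

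A *Koszul factor* is $B^{\otimes s}\otimes\Lambda(\mathbb C^s)$ with differential $\pm(\sum\gamma_i\psi^i)_{(0)}$ or $\pm(\sum\beta_i\psi^i)_{(0)}$. As a complex it is the free supercommutative algebra on an acyclic complex, so its cohomology is $\mathbb C$.

### The complexes

Let $\mathfrak l\subset\mathfrak g$ be a subalgebra of nilpotent matrices and $\chi$ a character of $\mathfrak l$. Put
$$C(\mathfrak l)=V^k(\mathfrak g)\otimes\Lambda(\mathfrak l),\qquad \Theta_{\mathfrak l}=\sum_iu_i\psi^i-\tfrac12\sum_{i,j}\psi_{[u_i,u_j]}\psi^i\psi^j.$$
Let $H(\mathfrak l,\chi)$ be the cohomology of $d=(\Theta_{\mathfrak l}-\psi^\chi)_{(0)}$.

For $a\in\mathfrak g$ normalising $\mathfrak l$, put $\hat a=a+\sum_i\psi_{[a,u_i]}\psi^i$ and $(a\cdot\xi)(u)=-\xi([a,u])$. Wick's theorem gives
$$\hat a_{(0)}\hat b=\widehat{[a,b]},\qquad \hat a_{(1)}\hat b=k\operatorname{tr}(ab)+\operatorname{tr}_{\mathfrak l}(\operatorname{ad}a\operatorname{ad}b),\qquad \hat a_{(n)}\psi^\xi=\delta_{n,0}\psi^{a\cdot\xi}\quad(n\ge0). \tag{3}$$
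By Lie's theorem, both traces vanish if $a,b$ generate a solvable algebra and one of them is nilpotent.

Moreover, **$\hat a$ commutes with $\Theta_{\mathfrak l}$**. The zero mode kills it by invariance. The vector $\hat a_{(1)}\Theta_{\mathfrak l}$ is a combination of the $\psi^i$ whose coefficients are the two traces in (3) for $b=u_i$, and these vanish. Higher modes give zero.

If $\mathfrak a$ is an abelian algebra of nilpotent matrices normalising $\mathfrak l$, with basis $a_i$ and $\mathfrak a\cap\mathfrak l=0$, then
$$\Theta_{\mathfrak l\oplus\mathfrak a}=\Theta_{\mathfrak l}+\sum_i\hat a_i\psi^{a_i^*}. \tag{4}$$

### W-algebras

Let $x$ be a semisimple matrix with integer eigenvalues, let $\mathfrak g_j$ be the eigenspaces of $\operatorname{ad}x$, and put $\mathfrak m_x=\mathfrak g_{>0}$. Call $x$ *good* for $f$ if $f\in\mathfrak g_{-1}$ and $\mathfrak g^f\cap\mathfrak m_x=0$. This holds if $f\in\mathfrak g_{-1}$ has a Jordan basis of $x$-eigenvectors in which the Jordan blocks occupy nested intervals of eigenvalues, that is, form a pyramid [EK]. The W-algebra is $H(\mathfrak m_x,\chi)$, where $\chi=\operatorname{tr}(f\,\cdot)$.

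We use the following facts from [KRW] and [KW, Theorem 4.1 and its proof].

* For $a\in\mathfrak p=\mathfrak g_{\le0}$, define $\hat a$ as above, projecting $[a,u_i]$ to $\mathfrak m_x$. These fields generate a universal affine vertex algebra $V^\kappa(\mathfrak p)$. The form $\kappa$ is given by (3) on $\mathfrak g_0$ and has $\mathfrak g_{<0}$ in its kernel.
* At every level, $\ker d\cap V^\kappa(\mathfrak p)$ maps isomorphically onto $H(\mathfrak m_x,\chi)$. We identify the two.
* Give $\hat a$ weight $\Delta=1-j$ for $a\in\mathfrak g_j$. The W-algebra is freely generated by $\Delta$-homogeneous fields $\hat a+(\text{terms of higher }x\text{-degree})$, where $a$ runs through a homogeneous basis of $\mathfrak g^f$. For $k\ne-N$, the grading $\Delta$ comes from a conformal vector.

### Three lemmas

**Lemma 1.** Let $a_1,\dots,a_s$ be commuting nilpotent matrices normalising $\mathfrak l$, and let $\eta$ stand for $\beta$ or $\gamma$. Then $\Xi=(\sum\hat a_i\eta_i)_{(0)}$ is a locally nilpotent derivation of $C(\mathfrak l)\otimes B^{\otimes s}$. It kills $\Theta_{\mathfrak l}$, $\hat a_i$ and $\eta_i$, and
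$$\Xi\psi^\xi=\sum_i\eta_i\psi^{a_i\cdot\xi},\qquad \Xi\beta_i=-\hat a_i\ \text{ if }\eta=\gamma,\qquad \Xi\gamma_i=\hat a_i\ \text{ if }\eta=\beta.$$

*Proof.* The formulas follow from (3). For $v\in C(\mathfrak l)$,
$$\Xi v=\sum_i\sum_{n\ge0}\hat a_{i(n)}v\otimes\partial^n\eta_i/n!.$$
Grade $C(\mathfrak l)$ by giving currents weight $1$ and ghosts weight $\frac12$. The graded pieces are finite-dimensional. The operators $\hat a_{i(n)}$ commute with each other, lower the weight for $n>0$, and are nilpotent on each piece for $n=0$. So $\Xi$ is nilpotent on each generator, and hence locally nilpotent. ∎

**Lemma 2.** Let $h$ normalise $\mathfrak l$, with $\operatorname{ad}h$ semisimple with integer eigenvalues. Put $J=\hat h$ and $\epsilon=J_{(1)}J\in\mathbb C$. There is an automorphism $\tau$ of $C(\mathfrak l)\otimes\Pi$ fixing $e^{\pm c}$, such that $\tau(c^*)=c^*-J-\frac\epsilon2c$ and
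$$\tau(v)=\exp\Big(\sum_{n\ge1}\tfrac1nJ_{(n)}c_{(-n)}\Big)(v\otimes e^{mc})\qquad(v\in C(\mathfrak l),\ J_{(0)}v=mv).$$

*Proof.* The commutative vertex algebra generated by $e^{\pm c}$ embeds, as a differential algebra, in $\mathbb C[Y,\partial Y,\dots][[t]]$ by $e^c\mapsto e^{tY}$. Under this embedding $\tau(v)=\exp(t(JY)_{(0)})v$. Since $(JY)_{(0)}$ is a derivation, $\tau$ is a homomorphism on $C(\mathfrak l)$.

The field $c^*-J-\frac\epsilon2c$ has norm $\epsilon-\epsilon=0$. Together with $e^{\pm c}$ it therefore generates a copy of $\Pi$. This copy commutes with $\tau(v)$, because the displayed formula gives $c^*_{(n)}\tau(v)=J_{(n)}\tau(v)$ and $c_{(n)}\tau(v)=0$ for $n\ge0$.

Thus $\tau$ is an endomorphism. Using $\tau(J)=J+\epsilon c$, one checks on $v$ and $c^*$ that the endomorphism attached to $-J$ is its inverse. ∎

**Lemma 3 (root exchange).** Let $x$ be good for $f$. Let $y$ be a projection of $\mathbb C^N$ commuting with $x$ and $f$, and put $x'=x-y$. Let $U^+,U^-\subset\mathfrak g$ be the subspaces of $(x,x')$-bidegree $(0,1)$ and $(1,0)$, and put $\mathfrak a=U^+\cap\mathfrak g^f$. Let $f_0$ have bidegree $(0,-1)$ and put $\chi'=\operatorname{tr}((f+f_0)\,\cdot)$. Suppose $U^+=\mathfrak a\oplus U$ with $\chi'(U)=0$. Then
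$$H(\mathfrak m_x\oplus\mathfrak a,\chi')\cong H(\mathfrak m_{x'},\chi').$$

*Proof.* Grade $\mathfrak g$ by $x-\frac12y$. The positive part is $\mathfrak n=U^+\oplus U^-\oplus\mathfrak b$, where $U^\pm$ have degree $\frac12$ and $\mathfrak b$ is the part of degree at least $1$. Both $U^+$ and $U^-$ are abelian. With $\mathfrak n_0=\mathfrak b\oplus\mathfrak a$ we have
$$\mathfrak l_1:=\mathfrak m_x\oplus\mathfrak a=\mathfrak n_0\oplus U^-,\qquad \mathfrak l_2:=\mathfrak m_{x'}=\mathfrak n_0\oplus U.$$
Degrees and $[f,\mathfrak a]=0$ give $[\mathfrak n,\mathfrak n]\subset\mathfrak n_0$, $\chi'([\mathfrak n,\mathfrak n_0])=0$ and $\chi'(U^-)=0$.

On $U^+\times U^-$ we have $\chi'([u,w])=\operatorname{tr}([f,u]w)$. The kernels of this pairing are $U^+\cap\mathfrak g^f=\mathfrak a$ and $U^-\cap\mathfrak g^f=0$. So there are bases $u_i$ of $U$ and $w_i$ of $U^-$, for $1\le i\le s$, with $\chi'([u_i,w_j])=\delta_{ij}$.

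In $C(\mathfrak n)\otimes B^{\otimes s}$ put
$$\Theta=\Theta_{\mathfrak n}-\psi^{\chi'}-\sum\beta_i\psi^{u_i^*}+\sum\gamma_i\psi^{w_i^*}.$$
Expand $\Theta_{\mathfrak n}$ by (4) for $\mathfrak n=\mathfrak l_1\oplus U$. On $\mathfrak l_1$ we have $u_i\cdot\chi'=-w_i^*$ and $u_i\cdot w_j^*=0$. Lemma 1 with $\Xi_1=(\sum\hat u_i\gamma_i)_{(0)}$ gives
$$e^{-\Xi_1}\Theta=\Theta_{\mathfrak l_1}-\psi^{\chi'}-\sum\beta_i\psi^{u_i^*}.$$
Now expand for $\mathfrak n=\mathfrak l_2\oplus U^-$. On $\mathfrak l_2$ we have $w_i\cdot\chi'=u_i^*$ and $w_i\cdot u_j^*=0$. With $\Xi_2=(\sum\hat w_i\beta_i)_{(0)}$ we get
$$e^{-\Xi_2}\Theta=\Theta_{\mathfrak l_2}-\psi^{\chi'}+\sum\gamma_i\psi^{w_i^*}.$$
So the two complexes become isomorphic after tensoring with Koszul factors. ∎

If $x$ and $x-y$ are both good for $f$, we may take $f_0=0$, and then $\mathfrak a=0$. In that case the lemma identifies the two models of the W-algebra. We define $W^k_\mu$ using the left-justified pyramid, and identify the other models used below with it in this way.

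## 3. Proof of Theorem A

Choose a basis $v_{X,j}$ of $\mathbb C^N$, with $1\le j\le\mu_X$, such that $fv_{X,j}=v_{X,j-1}$ and $v_{X,0}=0$. Let $\pi_X$ be the projection onto row $X$. Define $x$ by
$$xv_{X,j}=(j-1)v_{X,j}\quad(X<P),\qquad xv_{X,j}=jv_{X,j}\quad(X\ge P).$$
Since $\mu_X>p$ for $X<P$, the rows occupy nested intervals. So $x$ is good for $f$, and $W^k_\mu=H(\mathfrak m,\chi)$ with $\mathfrak m=\mathfrak m_x$.

For $P\le X<Y\le Q$, let $\iota_{XY}\in\mathfrak g_0\cap\mathfrak g^f$ send $v_{Y,j}$ to $v_{X,j}$ and kill the other rows. Put
$$a_i=\iota_{P+i-1,Q}\quad(1\le i\le r),\qquad \mathfrak a=\operatorname{span}(a_i),\qquad\mathfrak l=\mathfrak m\oplus\mathfrak a.$$
Let $G_i=\hat a_i\in W^k_\mu\subset C(\mathfrak m)$, and let $G=G_1$.

**Step 1: a complex for $W^k_\nu$.** Let $x'=x-\pi_Q$. Let $f_0$ be the matrix unit sending $v_{P,1}$ to $v_{Q,1}$. On rows $P$ and $Q$, the operator $f+f_0$ has the two Jordan chains
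$$v_{P,p},\dots,v_{P,1},v_{Q,1}\qquad\text{and}\qquad v_{Q,j+1}-v_{P,j}\quad(j=q-1,\dots,1).$$
So $f+f_0$ has type $\nu$. These chains occupy the $x'$-intervals $[0,p]$ and $[1,q-1]$. Since $\mu_X>p$ for $X<P$ and $\mu_X<q$ for $X>Q$, all the intervals are nested. Hence $H(\mathfrak m_{x'},\chi')=W^k_\nu$, where $\chi'=\operatorname{tr}((f+f_0)\,\cdot)$.

Apply Lemma 3 with $y=\pi_Q$. An element of $U^+\cap\mathfrak g^f$ is determined by the image of $v_{Q,q}$. This image can be any vector in the span of the other rows that has $x$-degree $q$ and is killed by $f^q$. Such vectors are spanned by the $v_{X,q}$ with $P\le X<Q$. Therefore $U^+\cap\mathfrak g^f=\mathfrak a$.

Since $\chi'(a_i)=\delta_{i,1}$, a complement $U\subset\ker\chi'$ exists. We obtain
$$H(\mathfrak l,\chi')\cong W^k_\nu,\qquad \psi^{\chi'}=\psi^\chi+\psi^1, \tag{5}$$
where in this section $\psi^i=\psi^{a_i^*}$.

**Step 2: a complex for $W^k_\mu$.** In $C(\mathfrak l)\otimes B^{\otimes r}$ put
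$$\Theta'=\Theta_{\mathfrak l}-\psi^\chi-\sum_i\gamma_i\psi^i=\Theta_{\mathfrak m}-\psi^\chi+\sum_i(G_i-\gamma_i)\psi^i.$$
Let $\Xi=(\sum G_i\beta_i)_{(0)}$. Since $a_i\cdot\chi=0$, Lemma 1 gives
$$e^\Xi\Theta'=\Theta_{\mathfrak m}-\psi^\chi-\sum_i\gamma_i\psi^i.$$
Thus $\Theta'_{(0)}$ is a differential with cohomology $W^k_\mu$. The class of $\gamma_1$ corresponds to $G$, because $e^\Xi\gamma_1=\gamma_1+G$ and $\gamma_1$ is exact in the Koszul factor.

**Step 3: localisation.** Embed the first copy of $B$ in $\Pi$, so that $B^{\otimes r}\subset\mathcal F_r$ and $\gamma_1=e^c$. The operator $\gamma_{1(-1)}$ commutes with the differential. By (2) and exactness of localisation,
$$H\big(C(\mathfrak l)\otimes\mathcal F_r,\Theta'_{(0)}\big)=W^k_\mu[G_{(-1)}^{-1}]. \tag{6}$$
The map from $W^k_\mu$ to (6) is induced by an inclusion of differential vertex algebras, so it is a homomorphism. It is injective because $G_{(-1)}$ is injective on $V^\kappa(\mathfrak p)$.

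**Step 4: splitting.** The elements $h=\pi_P-p/N$ and $b_i=\iota_{P,P+i-1}$, for $2\le i\le r$, commute with $f$ and normalise both $\mathfrak m$ and $\mathfrak a$. The $b_i$ are commuting nilpotent matrices, and
$$[h,a_j]=\delta_{j,1}a_1,\qquad [b_i,a_j]=\delta_{ij}a_1.$$
Form $\hat h$ and $\hat b_i$ with respect to $\mathfrak l$. They commute with $\Theta_{\mathfrak l}$, with $\psi^\chi$, and with $\psi^j$ for $j\ge2$.

The automorphism $\tau$ of Lemma 2 sends $\psi^1$ to $\psi^1e^{-c}$. For $\Xi'=(\sum_{i\ge2}\hat b_i\gamma_i)_{(0)}$ we have $e^{\Xi'}\psi^1=\psi^1-\sum_{i\ge2}\gamma_i\psi^i$. Therefore
$$e^{\Xi'}\tau(\Theta')=e^{\Xi'}\Big(\Theta_{\mathfrak l}-\psi^\chi-\psi^1-\sum_{i\ge2}\gamma_i\psi^i\Big)=\Theta_{\mathfrak l}-\psi^{\chi'}.$$
Both automorphisms fix $e^c$. By (5), the vertex algebra (6) is isomorphic to $W^k_\nu\otimes\mathcal F_r$, with $G\mapsto e^c$. This proves Theorem A. ∎

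### Ideals

Write $G^m=G_{(-1)}^m1$. For an ideal $K\subset W^k_\nu$, put $K^\flat=\Phi^{-1}(K\otimes\mathcal F_r)$.

**Lemma 4.**

(a) For each ideal $I\subset W^k_\mu$ there is an ideal $I^\sharp\subset W^k_\nu$ with $I[G_{(-1)}^{-1}]=I^\sharp\otimes\mathcal F_r$. It is proper if and only if no $G^m$ lies in $I$. Also $(K^\flat)^\sharp=K$ and $I\subset(I^\sharp)^\flat$.

(b) If $k\ne-N$ and no $G^m$ lies in $M_\mu$, then $M_\nu^\flat=M_\mu$ and $M_\mu^\sharp=M_\nu$.

*Proof.* (a) Consider the subcomplex $C_I=I\otimes\Lambda(\mathfrak a)\otimes\mathcal F_r$. It is a differential ideal of $C_{W^k_\mu}$. The fields $G_i,\hat h,\hat b_i$ lie in $W^k_\mu\otimes\Lambda(\mathfrak a)$. So the automorphisms of Steps 2 and 4, and their inverses, preserve the subspaces built from $I$.

By Steps 2 and 3, the cohomology of $C_I$ is $I[G_{(-1)}^{-1}]$. For $I=W^k_\mu$ this is all of (6), so in general it is an ideal of (6). After Step 4 the differential acts trivially on $\mathcal F_r$, so this ideal has the form $I^\sharp\otimes\mathcal F_r$. The other assertions are elementary properties of localisation.

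(b) Since $M_\mu^\sharp$ is proper, $M_\mu\subset(M_\mu^\sharp)^\flat\subset M_\nu^\flat$. The last ideal is proper, so $M_\mu=M_\nu^\flat$. Now apply $\sharp$. ∎

## 4. When is $G$ nilpotent in the simple quotient?

Keep the notation of Section 3, and put $\ell_i=i(k+N)-s_i(\mu)$, so that $\ell_0=0$.

**Proposition 5.** Suppose $k\ne-N$, and suppose $r=1$ or $p=q$. Then $G^m\in M_\mu$ if and only if $\ell_i\in\{0,1,\dots,m-1\}$ for some $q\le i\le p$.

We place the vectors $G^m$ in a simple highest-weight module over the finite W-algebra and compute there.

### 4.1. Zero modes

For $a\in\mathfrak g_j$, give $a,\hat a,\psi_a$ weight $1-j$, and give the ghost dual to $\psi_a$ weight $j$. For a field $w$ of weight $\Delta$, write $w_n=w_{(n+\Delta-1)}$.

In a $V^\kappa(\mathfrak p)$-module, the vectors killed by all $\hat a_n$ with $n>0$ form a $\mathfrak p$-module under
$$a\mapsto\hat a_0-(k+N)\operatorname{tr}(xa). \tag{7}$$
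On these vectors $w_0$ acts by a universal element $\bar w\in U(\mathfrak p)$, namely the image of $w$ in the Zhu algebra of $V^\kappa(\mathfrak p)$.

Let $Z=U(\mathfrak g)/\sum_{u\in\mathfrak m}U(\mathfrak g)(u-\chi(u))$, and identify $Z$ with $U(\mathfrak p)$. The finite W-algebra $U(\mathfrak g,f)\subset U(\mathfrak p)$ consists of the vectors of $Z$ killed by all $u-\chi(u)$. It is known to be the Zhu algebra of $W^k_\mu$ [DK]. We need this with the precise normalisation (7).

**Lemma 6.** $\{\bar w:w\in W^k_\mu\}=U(\mathfrak g,f)$.

*Proof.* The operators $a_n-\delta_{n,0}k\operatorname{tr}(xa)$ satisfy the standard level-$k$ affine relations. Use them to induce a $V^k(\mathfrak g)$-module from $Z$.

Take a basis of $\mathfrak m$ consisting of matrix units $u_i\in\mathfrak g_{j_i}$, and put
$$\omega=\prod_i(\psi_{u_i})_{(-1)}\cdots(\psi_{u_i})_{(-j_i)}1\in\Lambda(\mathfrak m).$$
This vector is killed by $(\psi_u)_n$ for $n\ge0$ and by $\psi^\xi_n$ for $n>0$. For diagonal $a\in\mathfrak g$, its $a$-weight is $\operatorname{tr}_{\mathfrak m}(\operatorname{ad}x\operatorname{ad}a)=N\operatorname{tr}(xa)$. For off-diagonal $a\in\mathfrak p$, the ghost part of $\hat a_0$ kills it. So $Z\otimes\omega$ is killed by the $\hat a_n$ with $n>0$, and (7) is the natural action of $\mathfrak p$ on $Z$.

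The zero mode of the cubic term of $\Theta_{\mathfrak m}$ also kills $\omega$. Hence
$$d(z\otimes\omega)=\sum_i(u_i-\chi(u_i))z\otimes\psi^{u_i^*}_0\omega\qquad(z\in Z).$$
For $w\in W^k_\mu$, the operator $w_0$ commutes with $d$. Applying it to the cocycle $1\otimes\omega$ gives $\bar w\in U(\mathfrak g,f)$.

The $\bar w$ form a subalgebra. For each homogeneous $a\in\mathfrak g^f$, it contains an element $a+(\text{terms of higher }x\text{-degree})$. The associated graded algebra of $U(\mathfrak g,f)$ for the corresponding filtration is $U(\mathfrak g^f)$ [BGK, Theorem 3.8]. So these elements generate $U(\mathfrak g,f)$. ∎

### 4.2. The shifted Yangian

Regard $\mathfrak{sl}_N$-modules as $\mathfrak{gl}_N$-modules on which the identity acts by zero. Draw the pyramid of $(x,f)$ with columns labelled by the eigenvalues of $x$, and with shorter rows above longer ones. Since $r=1$ or $p=q$, we can arrange that the rows above $P$ are exactly the rows $X>P$, and that $Q$ lies directly above $P$. Let $n_j$ be the height of column $j$.

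We use the following facts from [BK, §§2, 9, 10].

**(Y1)** The finite W-algebra of $\mathfrak{gl}_N$ has a triangular decomposition. Its middle part is generated by the coefficients of commuting series $D_X(u)=1+\sum_{i\ge1}D_X^{(i)}u^{-i}$, where $D_X^{(1)}=\pi_X+\text{const}$. Each pair of adjacent rows has raising and lowering generators, whose weights under the $\pi_X$ are plus and minus the corresponding simple root. Raising generators commute with the lowering generators of other pairs.

**(Y2)** For the pair $(Q,P)$, the raising generators are $E^{(i)}$ for $i>\sigma:=p-q$. The lowering generators are $F^{(j)}$ for $j\ge1$, and $F^{(1)}=\iota_{PQ}$. Put $F(u)=\sum F^{(j)}u^{-j}$ and $H(u)=D_Q(u)^{-1}D_P(u)=\sum H^{(j)}u^{-j}$. Then
$$[E^{(i)},F^{(j)}]=-H^{(i+j-1)},\qquad [F(u),F^{(1)}]=F(u)^2,$$
$$[D_Q(u),F^{(1)}]=-F(u)D_Q(u),\qquad [D_P(u),F^{(1)}]=F(u)D_P(u).$$

**(Y3)** Let $v$ be a vector of a $\mathfrak p$-module killed by $\mathfrak g_{<0}$ and by the matrix units $e_{\alpha\alpha'}\in\mathfrak g_0$ with box $\alpha$ above box $\alpha'$. Suppose the diagonal matrix unit in row $X$ and column $j$ acts on $v$ by $\theta_{X,j}$. Then
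$$D_X(u)v=\prod_{j\text{ in row }X}\Big(1+\frac{\theta_{X,j}+\rho_j}{u}\Big)v,$$
where the constants $\rho_j$ satisfy $\rho_{j+1}-\rho_j=n_j$.

Here is how (Y3) follows from the explicit formula in [BK, §9]. That formula writes $D_X^{(i)}$ as a signed sum of products $\tilde e_{\alpha_1\alpha'_1}\cdots\tilde e_{\alpha_s\alpha'_s}$ of matrix units of $\mathfrak p$, with the diagonal ones shifted by $\rho$. The boxes $\alpha_1,\alpha'_s$ lie in row $X$. The boxes $\alpha'_t,\alpha_{t+1}$ lie in a common row, and $\alpha'_t$ is strictly to the left of $\alpha_{t+1}$ unless that row is above $X$.

Only factors in $\mathfrak g_0$ contribute on $v$. Reading a contributing product from the right, one finds inductively that each factor commutes with those to its right, and so must be diagonal or lower triangular. Since the product begins and ends in row $X$, all its factors are diagonal. The remaining terms are the products of $i$ diagonal factors in increasing columns, each with sign $+$. This gives (Y3).

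### 4.3. The highest weight

Let $y=\sum_{X>P}\pi_X$. Its traceless part gives a current $\hat y\in W^k_\mu$. Twist the vacuum module of $V^\kappa(\mathfrak p)$ by spectral flow along $\hat y$ [Li]. If $[y,a]=\varepsilon a$, then $\hat a_n$ now acts as
$$\hat a_{n+\varepsilon}+\delta_{n,0}\kappa(y,a).$$
Since $\hat y\in W^k_\mu$, the subspaces $W^k_\mu$ and $M_\mu$ remain $W^k_\mu$-submodules, and their quotient remains simple.

The twisted module is graded by $\Delta+\hat y_{(0)}$. This grading is nonnegative, because generators have $\Delta\ge1$ and $\varepsilon\ge-1$. Let $L$ be the degree-zero part of the twisted $W_{k,\mu}$. The top space of a simple graded module is simple under the zero modes. So, by Lemma 6, $L$ is a simple $U(\mathfrak g,f)$-module.

Let $v\in L$ be the vacuum. Since $[y,\iota_{PQ}]=-\iota_{PQ}$,
$$v_m:=(F^{(1)})^mv=G^m\bmod M_\mu.$$

The twisted vacuum of $V^\kappa(\mathfrak p)$ satisfies the hypotheses of (Y3). By weights, it is killed by all raising generators. So $L$ is a simple highest-weight module. In particular, a vector of lower weight in $L$ that is killed by all raising generators is zero.

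We now compute the highest weight. Let $Y_j$ be the trace of $y$ on column $j$. For traceless diagonal $a$, formula (3) gives
$$\kappa(y,a)=\sum_{X,j}a_{X,j}\big((k+N-n_j)y_X+Y_j\big).$$
By (7), up to a constant independent of $X$ and $j$,
$$\theta_{X,j}=(k+N-n_j)y_X+Y_j-(k+N)j.$$
For $1\le j\le p$ we have $n_j=s_j(\mu)-s_{j-1}(\mu)$ and $Y_j=n_j-P$. In this range $\rho_j+n_j-s_j(\mu)$ is constant, and $k+N-n_j=\ell_j-\ell_{j-1}$. Hence there is a constant $A$ with
$$\theta_{P,j}+\rho_j=A-\ell_j\quad(1\le j\le p),\qquad \theta_{Q,j}+\rho_j=A-\ell_{j-1}\quad(1\le j\le q).$$
Put $z=u+A$. The ratio of the two products in (Y3) telescopes:
$$H(u)v=h_0(u)v,\qquad h_0(u)=u^{-\sigma}\frac{R(z)}z,\qquad R(z)=\prod_{i=q}^p(z-\ell_i). \tag{8}$$
All rational functions are expanded in $u^{-1}$.

### 4.4. Proof of Proposition 5

The series $zh_0(u)$ has no term $u^{-j}$ with $j>\sigma$. By (Y1) and (Y2), all raising generators therefore kill $(F^{(j+1)}+AF^{(j)})v$ for $j\ge1$. These vectors vanish, so $F(u)v=z^{-1}v_1$.

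The relation $[F(u),F^{(1)}]=F(u)^2$ now gives, by induction,
$$F(u)v_m=(z-m)^{-1}v_{m+1}.$$
On passing from $v_m$ to $v_{m+1}$, the eigenvalues of $D_P(u)$ and $D_Q(u)$ are therefore multiplied by $1+(z-m)^{-1}$ and $1-(z-m)^{-1}$ respectively. Starting from (8), we get $H(u)v_l=h_l(u)v_l$, where
$$h_l(u)=u^{-\sigma}\frac{R(z)(z+1)}{(z-l+1)(z-l)},\qquad \sum_{l=0}^{m-1}h_l(u)=m\,u^{-\sigma}\frac{R(z)}{z-m+1}.$$

By (Y2), $E^{(i)}v_m$ equals $-v_{m-1}$ times the coefficient of $u^{-i}$ in this sum. The difference $(R(z)-R(m-1))/(z-m+1)$ is a polynomial in $u$, so it does not contribute for $i>\sigma$. Thus
$$\sum_{i>\sigma}u^{\sigma-i}E^{(i)}v_m=-\frac{m\,R(m-1)}{z-m+1}\,v_{m-1}. \tag{9}$$
The other raising generators kill $v_m$.

If $R(m-1)=0$, it follows that $v_m=0$. If $R(m-1)\ne0$ and $v_{m-1}\ne0$, then $v_m\ne0$. This proves the proposition. ∎

For $\mu=(2,1)$, the coefficient in (9) is $-m(m-k-2)(m-2k-4)$. This agrees with the direct computation in [AKR, Lemma 6.1].

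## 5. Associated varieties and the proof of Theorem B

Assume $k\ne-N$. For a vertex superalgebra $V$, let $R_V=V/V_{(-2)}V$ be its $C_2$-algebra and $X(V)$ the reduced spectrum of $R_V$. We use the following standard facts.

* We have $R_{W^k_\mu}=\mathbb C[f+\mathfrak m^\perp]^{\exp\mathfrak m}=\mathbb C[S_\mu]$ [DK, Ar, GG]. For an ideal $I$, the variety $X(W^k_\mu/I)$ is a closed Poisson subvariety of $S_\mu$. It contains $f_\mu$ if and only if $I$ is proper.
* The symplectic leaves of $S_\mu$ are the components of its intersections with adjoint orbits [GG].

For $\lambda\ge\mu$, the variety $\overline{\mathbb O}_\lambda\cap S_\mu$ is normal, by [KP] and transversality. It is connected because it contracts to $f_\mu$. Hence $\mathbb O_\lambda\cap S_\mu$ is a single nonempty leaf. So $X(W^k_\mu/I)$ contains this intersection as soon as it meets $\mathbb O_\lambda$.

**Lemma 7.** Let $\mu\to\nu$ be a move, let $\lambda\ge\nu$, and let $I\subset W^k_\mu$ be an ideal. Then $X(W^k_\mu/I)$ meets $\mathbb O_\lambda$ if and only if $X(W^k_\nu/I^\sharp)$ does.

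*Proof.* We have $R_\Pi=\mathbb C[e^{\pm c},c^*]$ and $R_B=\mathbb C[\beta,\gamma]$. By Theorem A, $\Phi$ induces a surjection
$$\mathbb C[S_\mu][G^{-1}]\to\mathbb C[S_\nu]\otimes R_{\mathcal F_r}.$$
Both sides are finitely generated domains of the same dimension, so this is an isomorphism. We obtain
$$\Phi^*:S_\nu\times X(\mathcal F_r)\xrightarrow{\ \sim\ }S_\mu\cap\{G\ne0\}.$$
By Lemma 4(a), $\Phi^*$ maps $X(W^k_\nu/I^\sharp)\times X(\mathcal F_r)$ onto $X(W^k_\mu/I)\cap\{G\ne0\}$.

We claim that $\Phi^*(z,z')$ is conjugate to $z$. For any of our complexes $C\supset V^k(\mathfrak g)$, call a homomorphism $\xi:R_C\to\mathbb C$ with $\xi\circ d=0$ a *point* of $C$. A point determines an element $\xi|_{\mathfrak g}\in\mathfrak g^*\cong\mathfrak g$, and also a point of the associated variety of the cohomology. For a standard W-algebra complex, the points form $f+\mathfrak m^\perp$, and each is conjugate to its image in the slice.

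The map $\Phi$ was built from three kinds of maps.

1. Inclusions of a complex into its tensor product with a Koszul factor. Points restrict along these, and also extend by zero, without changing $\xi|_{\mathfrak g}$.
2. The inclusion given by $B\subset\Pi$. Points restrict along it without changing $\xi|_{\mathfrak g}$.
3. The automorphisms of Lemmas 1 and 2. In $R_C$ all derivatives vanish, and so does $c=e^{-c}\partial e^c$. These automorphisms therefore act on $\mathfrak g\subset R_C$ by $\exp(\pm\sum\eta_i\operatorname{ad}a_i)$ and by $(e^c)^{\pm\operatorname{ad}h}$. They replace $\xi|_{\mathfrak g}$ by a conjugate.

Lifting $(z,z')$ to a point and transporting it back through these maps proves the claim.

The "if" direction of the lemma is now immediate. Conversely, suppose $X(W^k_\mu/I)$ meets $\mathbb O_\lambda$. Then it contains all of $\mathbb O_\lambda\cap S_\mu$, and hence the nonempty set $\Phi^*((\mathbb O_\lambda\cap S_\nu)\times X(\mathcal F_r))$. So $X(W^k_\nu/I^\sharp)$ meets $\mathbb O_\lambda$. ∎

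**Proof of Theorem B.** Condition $\star(\mu,\lambda)$ is equivalent to
$$\min\{s_i(\mu),i(k+N)\}=\min\{s_i(\lambda),i(k+N)\}\quad\text{whenever }i(k+N)\in\mathbb Z.$$
Each $s_i$ is order-reversing. So, for $\mu\le\nu\le\lambda$,
$$\star(\mu,\lambda)\iff\star(\mu,\nu)\text{ and }\star(\nu,\lambda). \tag{10}$$
For a move $\mu\to\nu$, we have $s_i(\nu)=s_i(\mu)-1$ for $q\le i\le p$, and $s_i(\nu)=s_i(\mu)$ otherwise. Thus $\star(\mu,\nu)$ says that none of $\ell_q,\dots,\ell_p$ lies in $\mathbb Z_{\ge0}$.

*Conditions 2 and 3 are equivalent.* Fix $\lambda$ and use downward induction on $\mu$. Both conditions hold when $\mu=\lambda$. Otherwise choose a move $\mu\to\nu\le\lambda$ with $r=1$ or $p=q$.

If $\star(\mu,\nu)$ fails, Proposition 5 and Lemma 4 give $M_\mu^\sharp=W^k_\nu$. Then condition 2 fails by Lemma 7, and condition 3 fails by (10).

If $\star(\mu,\nu)$ holds, the same results give $M_\mu^\sharp=M_\nu$. By Lemma 7 and (10), each condition for $(\mu,\lambda)$ is equivalent to the same condition for $(\nu,\lambda)$. The induction hypothesis applies.

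*Arbitrary moves.* Now let $\mu\to\nu$ be any move. The ideal $M_\mu^\sharp$ is proper if and only if $X(W^k_\nu/M_\mu^\sharp)$ meets $\mathbb O_\nu$. By Lemma 7, this holds if and only if $X(W_{k,\mu})$ meets $\mathbb O_\nu$. By the equivalence just proved,
$$M_\mu^\sharp\text{ is proper}\iff\star(\mu,\nu). \tag{11}$$

*Conditions 1 and 3 are equivalent.* Condition 1 says that applying $\flat$ to $M_\lambda$ successively along the chain gives $M_\mu$. We use induction on the length of the chain, the empty chain being trivial. Let $\mu\to\nu$ be the first move. Let $K\subset W^k_\nu$ be the proper ideal obtained from $M_\lambda$ along the rest of the chain.

Suppose $\star(\mu,\lambda)$ holds. By (10) and induction, $K=M_\nu$. By (11) and Lemma 4(b), $K^\flat=M_\mu$.

Conversely, suppose $K^\flat=M_\mu$. Then $M_\mu^\sharp=K$ is proper, so $\star(\mu,\nu)$ holds by (11). Lemma 4(b) gives $K=M_\nu$, so $\star(\nu,\lambda)$ holds by induction. Now (10) gives $\star(\mu,\lambda)$. ∎
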